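\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PR}{\mathbb{P}}
\newcommand{\var}{\mathrm{Var}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\tb}{\bar\vartheta}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cB}{\mathcal{B}}
\title{Concentration of the Lov\'asz number of Erd\H{o}s--R\'enyi random graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\tb(G)$ be the Lov\'asz number of the complement of $G$. We prove that $\var(\tb(G(n,p)))\le Cp$ whenever $p$ is bounded away from $1$ and $np$ exceeds a constant, together with sub-Gaussian tail inequalities at this scale. In particular, the Lov\'asz number of $G(n,1/2)$ has bounded variance. This improves the polylogarithmic bound of Arora and Bhaskara. It also extends Coja-Oghlan's theorem on concentration in an interval of constant length from $p<n^{-1/2-\epsilon}$ to all $p$ bounded away from $1$. For bounded average degree the order of our bound cannot be improved. The proof rests on a delocalization inequality for the optimal solutions of the semidefinite program.
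\end{abstract}

\section{Introduction}

In the random graph $G(n,p)$, each pair of vertices of $[n]=\{1,\dots,n\}$ forms an edge with probability $p$, independently of all other pairs. For a graph $G$ on $[n]$, let $\cX(G)$ be the cone of positive semidefinite $n\times n$ matrices $X$ such that $X_{ij}=0$ whenever $i\ne j$ and $ij$ is not an edge. Writing $\one$ for the all-ones vector, set
\begin{equation}\label{eq:def}
\tb(G)=\max\left\{\one^TX\one:\ X\in\cX(G),\ \tr X=1\right\}.
\end{equation}
This is the Lov\'asz number $\vartheta$ of the complement of $G$ \cite{Lo}, and it lies between the clique number and the chromatic number of $G$. Thus $\tb(G(n,p))$ has the law of $\vartheta(G(n,1-p))$. If $X$ is also required to have nonnegative entries, one obtains the \emph{vector chromatic number} \cite{KMS,Sc}. Every statement and proof below applies to it without change.

The typical size of $\tb(G(n,p))$ has been studied by Juh\'asz \cite{Ju}, Coja-Oghlan \cite{CO}, Banks and Trevisan \cite{BT}, and recently Potechin and Xu \cite{PX}, among others. It is of order $\sqrt{np}$ in the range we consider.

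Our subject is the size of its fluctuations. Coja-Oghlan \cite{CO} proved a general tail bound, which for $p=1/2$ gives a window of order $n^{1/4}$. He also showed that an interval of constant length suffices when $p<n^{-1/2-\epsilon}$. Arora and Bhaskara \cite{AB} reduced the window for $p=1/2$ to a power of $\log n$. To our knowledge these are the best bounds available. They leave open whether the Lov\'asz number of a dense random graph is concentrated in a window of \emph{bounded} length. The two quantities it most resembles behave in opposite ways. The largest eigenvalue has bounded variance, by a theorem of Alon, Krivelevich, and Vu \cite{AKV}. The chromatic number of $G(n,1/2)$ has polynomially large fluctuations for infinitely many $n$, as shown by Heckel \cite{He}.

We answer this question affirmatively for all $p$ bounded away from $1$. More precisely, as soon as $np$ exceeds a constant,
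\begin{equation}\label{eq:main}
\var\left(\tb(G(n,p))\right)\le Cp
\end{equation}
(Theorem \ref{thm:var}). So the length of the window even tends to zero with $p$. We also prove tail inequalities (Theorem \ref{thm:tail}) and a version that is uniform along the random graph process (Proposition \ref{prop:unif}).

The guiding idea is due to Lugosi, Mendelson, and Zhivotovskiy \cite{LMZ}. They proved the analogue of \eqref{eq:main} for the largest eigenvalue of the adjacency matrix. Their argument shows that the top eigenvector is \emph{delocalized} with very high probability, building on Mitra \cite{Mi}, and inserts this into a concentration inequality. Here the part of the eigenvector is played by the diagonal $\pi=(X_{11},\dots,X_{nn})$ of a maximizer in \eqref{eq:def}. Indeed, $(\sqrt{\pi_i})_i$ is a top eigenvector of the matrix obtained by rescaling $X$ to unit diagonal. We prove that
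\[
\sum_{i=1}^n\pi_i^2\le \frac Cn ,
\]
which is the smallest possible order for a probability vector.

The difficulty is that the entries of this matrix are chosen by an optimization over the whole graph. They are not independent, and no spectral gap is known. We replace the eigenvector arguments of \cite{LMZ,Mi} by the first-order optimality condition, combined with an estimate that holds simultaneously for all feasible matrices (Lemma \ref{lem:triangle}). That estimate concerns a signed count of triangles, closely related to the parity tensor of Frieze and Kannan \cite{FK}. Grothendieck's inequality is used as in Gu\'edon and Vershynin \cite{GV}. The use of Talagrand's inequality for the Lov\'asz number goes back to \cite{CO}.

Section \ref{sec:results} states the results, and Section \ref{sec:proofs} contains the proofs.

\section{Results}\label{sec:results}

Throughout, $p_0\in[1/2,1)$ is fixed. The letters $c,C$ denote positive constants that depend only on $p_0$ and may change from line to line. The constant $d_0$ is sufficiently large in terms of $p_0$. We abbreviate $\tb_p=\tb(G(n,p))$.

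\subsection{Variance of the Lov\'asz number}

\begin{theorem}\label{thm:var}
For all $n$ and all $p\in[d_0/n,p_0]$,
\[
\var(\tb_p)\le Cp .
\]
Moreover, $\var(\tb_p)\le C$ for all $n$ and all $p\in[0,p_0]$.
\end{theorem}

In particular, $\vartheta(G(n,p))$ has bounded variance for every fixed $p\in(0,1)$. If $p\to0$ and $np\ge d_0$, then $\tb_p-\E\tb_p\to0$ in probability.

Some lower bound on $np$ is needed for the first inequality. For $p=1/(2n)$, the graph is a nonempty forest with probability bounded away from zero, and then $\tb_p=2$. It also contains a triangle with probability bounded away from zero, and then $\tb_p\ge3$.

The next statement shows that the order in Theorem \ref{thm:var} is attained when the average degree is bounded.

\begin{proposition}\label{prop:lower}
There is a constant $K>1$ such that every interval $[q,Kq]\subset[d_0/n,p_0]$ contains a value $p$ with $\var(\tb_p)\ge c/n$.
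\end{proposition}

When $np\to\infty$ a gap remains between $1/n$ and $p$. We expect $1/n$ to be the true order, but we do not prove this. We also do not treat $p\to1$.

\subsection{Tail inequalities and the random graph process}

Define
\[
\delta=C\min\left\{n^{-4},\ \exp\left(-\frac{cnp}{\log^4n}\right)\right\}.
\]

\begin{theorem}\label{thm:tail}
Let $p\in[d_0/n,p_0]$ and let $M$ be a median of $\tb_p$. For all $t>0$,
\[
\PR\{\tb_p\le M-t\}\le4e^{-ct^2/p}
\qquad\text{and}\qquad
\PR\{\tb_p\ge M+t\}\le2e^{-ct^2/p}+\delta .
\]
\end{theorem}

Thus both tails are sub-Gaussian at scale $\sqrt p$ for $t\le p\sqrt n/\log^2n$. Up to logarithmic factors, this is the range obtained in \cite{LMZ} for the largest eigenvalue.

Now couple all values of $p$ in the usual way: attach independent uniform labels in $[0,1]$ to the pairs, and keep the pairs whose label is below $p$.

\begin{proposition}\label{prop:unif}
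With probability at least $1-Cn^{-3}$,
\[
|\tb_p-\E\tb_p|\le C\sqrt{p\log n}\qquad\text{for all }p\in[d_0/n,p_0].
\]
\end{proposition}

\section{Proofs}\label{sec:proofs}

We write $d=np$ and assume $d\ge d_0$, so that $n$ is also large. The symbol $\|\cdot\|$ is the Euclidean norm of a vector and the spectral norm of a matrix. The Frobenius norm is $\|\cdot\|_F$, and $\circ$ is the entrywise product. For $S\subset[n]$, let $\one_S$ be its indicator vector, and let $\pi(S)=\sum_{i\in S}\pi_i$. For a matrix $B$, the matrix $B_S$ is obtained by setting the rows and columns outside $S$ to zero. Finally, $N(i)$ is the set of neighbors of $i$, $N^k[S]$ is the set of vertices within distance $k$ of $S$, and $N[S]=N^1[S]$.

\subsection{Proof of Theorems \ref{thm:var} and \ref{thm:tail}}

The main ingredient is the following delocalization inequality. It is proved in Sections \ref{sec:dense} and \ref{sec:sparse}.

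\begin{lemma}\label{lem:deloc}
Let $p\in[d_0/n,p_0]$. With probability at least $1-\delta$, we have $c\sqrt d\le\tb_p\le C\sqrt d$, and the diagonal $\pi$ of every maximizer in \eqref{eq:def} satisfies $\|\pi\|^2\le C/n$.
\end{lemma}

We also need two deterministic facts.

\begin{lemma}\label{lem:opt}
Let $X$ be a maximizer in \eqref{eq:def}, with diagonal $\pi$, and let $\theta=\tb(G)$. Then
\begin{equation}\label{eq:kkt}
X\one=\theta\pi .
\end{equation}
If $G$ and $G'$ induce the same graph on $[n]\setminus D$, then $\tb(G')\ge\theta\,(1-\pi(D))$.
\end{lemma}

\begin{proof}
For every vector $z$ with positive entries, the matrix $(z_iz_jX_{ij})$ belongs to $\cX(G)$. Hence $z^TXz\le\theta\sum_i\pi_iz_i^2$, with equality at $z=\one$. Differentiating at this point gives \eqref{eq:kkt}.

Let $W=[n]\setminus D$. We may assume $\pi(W)>0$. By the Cauchy--Schwarz inequality and \eqref{eq:kkt},
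\[
\one_W^TX\one_W\ge\frac{(\one_W^TX\one)^2}{\one^TX\one}=\theta\,\pi(W)^2 .
\]
Since $X_W/\pi(W)$ is feasible for $G'$, the second claim follows.
\end{proof}

\noindent{\bf Proof of Theorem \ref{thm:tail}.}
Regard $G(n,p)$ as a vector of $n$ independent coordinates, where the $i$-th coordinate lists the edges from $i$ to $\{1,\dots,i-1\}$. Let $D(G,G')$ be the set of coordinates in which $G$ and $G'$ differ. The two graphs induce the same graph outside $D(G,G')$. Talagrand's inequality \cite{Ta} states that, for every set $\mathcal A$ of graphs and every $s>0$,
\[
\PR\{\mathcal A\}\,\PR\{d_T(G,\mathcal A)\ge s\}\le e^{-s^2/4},
\qquad
d_T(G,\mathcal A)=\sup_{\alpha\ge0,\,\|\alpha\|=1}\ \min_{G'\in\mathcal A}\sum_{i\in D(G,G')}\alpha_i .
\]
Let $\mathcal G$ be the event of Lemma \ref{lem:deloc}, and let $\mathcal A=\{\tb\le a\}$. Suppose that $G\in\mathcal G$ and $\theta=\tb(G)\ge a+t$. By Lemma \ref{lem:opt}, $\theta\,\pi(D(G,G'))\ge t$ for every $G'\in\mathcal A$. The choice $\alpha=\pi/\|\pi\|$ gives
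\[
d_T(G,\mathcal A)\ge\frac{t}{\theta\|\pi\|}\ge\frac{ct}{\sqrt p}.
\]
Therefore
\[
\PR\{\tb_p\le a\}\ \PR\left(\{\tb_p\ge a+t\}\cap\mathcal G\right)\le e^{-ct^2/p}.
\]
Taking $a=M$ gives the upper tail. Taking $a=M-t$ and using $\delta\le1/4$ gives the lower tail. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{thm:var}.}
Since $1\le\tb_p\le n$, integrating the tails of Theorem \ref{thm:tail} gives
\[
\E(\tb_p-M)^2\le Cp+n^2\delta\le Cp .
\]
Now let $p<d_0/n$. If $d_0/n\le p_0$, then monotonicity in $p$ and Lemma \ref{lem:deloc} give $\E\tb_p^2\le\E\tb_{d_0/n}^2\le C$. Otherwise $n$ is bounded and there is nothing to prove. \qed

\subsection{Delocalization bounds for large degrees}\label{sec:dense}

Let $A$ be the adjacency matrix of $G=G(n,p)$, and let
\[
\Xi=(\xi_{ij})=\frac{A-\E A}{1-p},
\]
with columns $\xi_1,\dots,\xi_n$. Then $\xi_{ii}=0$, $\xi_{ij}=1$ on edges, and $\xi_{ij}=-p/(1-p)$ on non-edges. Consequently
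\begin{equation}\label{eq:replace}
B_{ij}=B_{ij}\xi_{ij}\qquad\text{for all }B\in\cX(G)\text{ and }i\ne j .
\end{equation}
In particular, for $B\in\cX(G)$ and $W\subset[n]$,
\begin{equation}\label{eq:upper}
\one_W^TB\one_W\le(1+\|\Xi_W\|)\,\tr B_W .
\end{equation}
In the other direction, we use Hoffman's bound in the following form. If $A'$ is the adjacency matrix of a spanning subgraph of $G$, then
\begin{equation}\label{eq:hoffman}
\|A'-\E A\|\le C\sqrt d\quad\Longrightarrow\quad\tb(G)-1\ge c\sqrt d .
\end{equation}
Indeed, with $\mu=\|A'-\E A\|+1$, the matrix $(I+A'/\mu)/n$ is feasible, and $\one^TA'\one/n\ge d-\mu\ge d/2$.

Set
\[
L=\frac{\varepsilon d}{\log^4n},
\]
where $\varepsilon\in(0,1)$ is a small constant chosen at the end of this section. Until that choice is made, the constants $c,C$ do not depend on $\varepsilon$. In this section we assume $L\ge4\log n$.

We use a standard bound on the norm. For a fixed set $W$ and $s\ge\sqrt{\log n}$,
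\[
\PR\left\{\|\Xi_W\|\ge C\left(\sqrt{p|W|}+s\right)\right\}\le e^{-s^2}.
\]
It follows from the bound $\E\|\Xi_W\|\le C(\sqrt{p|W|}+\sqrt{\log n})$, which is \cite[Corollary 3.6]{BvH} after symmetrization, and the concentration inequality of \cite{AKV}. Apply it to $W=[n]$ with $s^2=L$. Then, conditionally on $N(i)$, apply it to $W=N(i)$ with $s^2=2L$. Since $|N(i)|\le\|\xi_i\|^2\le\|\Xi\|^2$, we find that with probability at least $1-2e^{-L}$,
\begin{equation}\label{eq:norms}
\|\Xi\|\le C\sqrt d
\qquad\text{and}\qquad
1+\max_i\|\Xi_{N(i)}\|\le\kappa:=C\left(\sqrt{dp}+\sqrt L\right).
\end{equation}

For $S\subset[n]$, let $\cB(S)$ be the set of matrices $B\in\cX(G)$ such that $B=B_S$ and all diagonal entries are at most $1$. The next lemma is the central estimate.

\begin{lemma}\label{lem:triangle}
With probability at least $1-3e^{-L}$, both \eqref{eq:norms} and the following hold. For every $m\in[n]$, all sets $U,S$ of size at most $m$, and every $B\in\cB(S)$,
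\begin{equation}\label{eq:triangle}
\sum_{i\in U}\left(\xi_i^TB\xi_i\right)^2\le Cd^2|S|\left(\left(\frac mn\right)^{1/4}+\frac Ld\right).
\end{equation}
\end{lemma}

\begin{proof}
Write $k=|S|$ and $d_S(i)=|N(i)\cap S|$. Decompose
\[
\xi_i^TB\xi_i=\sum_{j\in S}B_{jj}\xi_{ij}^2+q_i(B),
\qquad
q_i(B)=\sum_{j\ne l}B_{jl}\xi_{ij}\xi_{il}.
\]
We work on the event \eqref{eq:norms}.

\emph{The diagonal term.} We have
\begin{equation}\label{eq:diag}
\sum_{j\in S}\xi_{ij}^2\le d_S(i)+Cp^2k,
\qquad
d_S(i)\le pk+|(\Xi\one_S)_i|,
\qquad
\|\Xi\one_S\|^2\le Cdk .
\end{equation}
Hence the squares of the diagonal terms, summed over $U$, contribute at most
\[
C(p^2k^2m+dk)\le Cd^2k\left((m/n)^2+1/d\right).
\]
This is within the bound \eqref{eq:triangle}, so it remains to estimate $\sum_{i\in U}q_i(B)^2$.

\emph{Reduction to disjoint sets.} Let $R$ be a uniformly random subset of $[n]$. The nonzero terms of $q_i(B)$ have $i,j,l$ distinct, so
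\[
q_i(B)=8\,\E_R\left[\one_{\{i\in R\}}\,q_i(B_{S\setminus R})\right].
\]
By Jensen's inequality, it suffices to prove the bound for the pairs $(U\cap R,\,S\setminus R)$. From now on, $U$ and $S$ are disjoint.

\emph{A union bound.} For $w\in\mathbb R^U$, define the $S\times S$ matrix
\[
Q(w)_{jl}=\sum_{i\in U}w_i\xi_{ij}\xi_{il}.
\]
By \eqref{eq:replace} and Grothendieck's inequality, for every $B\in\cB(S)$,
\begin{equation}\label{eq:groth}
\sum_{i\in U}w_iq_i(B)=\sum_{j\ne l}B_{jl}\,\xi_{jl}\,Q(w)_{jl}
\le2\max_{s,s'\in\{\pm1\}^S}\ \sum_{j\ne l}s_js'_l\,\xi_{jl}\,Q(w)_{jl}.
\end{equation}
The matrix $Q(w)$ depends only on the pairs between $U$ and $S$. It is therefore independent of the bounded, centered variables $\xi_{jl}$ with $j,l\in S$. Put
\[
E_m=m\log(en/m)+L .
\]
By Hoeffding's inequality, for fixed $U,S,w,s,s'$, the last sum in \eqref{eq:groth} exceeds $C\sqrt{E_m}\,\|Q(w)\|_F$ with probability at most $e^{-7E_m}$.

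Let $w$ range over a fixed $1/2$-net of the unit sphere of $\mathbb R^U$ of size at most $5^m$. For each $m$, the number of choices of $(U,S,w,s,s')$ is at most $(en/m)^{2m}20^m\le e^{5E_m}$. So all these bounds hold simultaneously, for all $m$, with probability at least $1-ne^{-2L}\ge1-e^{-L}$. We now work on this event as well.

Let $\Gamma_{ii'}=\sum_{j\in S}\xi_{ij}\xi_{i'j}$ for $i,i'\in U$. This matrix is positive semidefinite and $\|\Gamma\|\le\|\Xi\|^2$. For a unit vector $w$, Schur's inequality for entrywise products gives
\[
\|Q(w)\|_F^2=w^T(\Gamma\circ\Gamma)w\le\|\Gamma\|\max_i\Gamma_{ii}\le Cd\max_i\Gamma_{ii}.
\]
The right-hand side of \eqref{eq:groth} is a seminorm in $w$, so its supremum over the sphere is at most twice its maximum over the net. We conclude that, for all disjoint $U,S$ of size at most $m$ and all $B\in\cB(S)$,
\begin{equation}\label{eq:chaos}
\sum_{i\in U}q_i(B)^2\le CE_m\,d\,\max_{i\in U}\sum_{j\in S}\xi_{ij}^2 .
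\end{equation}

\emph{Two ways of using \eqref{eq:chaos}.} Let $u=(m/n)\log(en/m)\le1$. First, the maximum in \eqref{eq:chaos} is at most $Ck$, and so
\begin{equation}\label{eq:first}
\sum_{i\in U}q_i(B)^2\le Cd^2k\left(\frac up+\frac Ld\right).
\end{equation}
For the second bound, split $U$ into $U_0=\{i\in U:d_S(i)\le2pk\}$ and $U_1=U\setminus U_0$. By \eqref{eq:diag} and \eqref{eq:chaos},
\[
\sum_{i\in U_0}q_i(B)^2\le CE_m\,dpk\le Cd^2k\left(u+\frac Ld\right).
\]
For $i\in U_1$, the restriction of $\xi_i$ to $S$ is $(\one_{N(i)\cap S}-p\one_S)/(1-p)$. Hence, by \eqref{eq:upper} and \eqref{eq:norms},
\begin{align*}
\xi_i^TB\xi_i&\le C\left(\one_{N(i)\cap S}^TB\one_{N(i)\cap S}+p^2\one_S^TB\one_S\right)\\
&\le C\left(\kappa\,d_S(i)+p^2k\sqrt d\right)\le C\kappa\,d_S(i).
\end{align*}
The last step uses $pk<d_S(i)$ and $p\sqrt d\le C\kappa$. The diagonal term is at most $Cd_S(i)$, so $|q_i(B)|\le C\kappa\,d_S(i)$. Moreover, $d_S(i)\le2|(\Xi\one_S)_i|$ on $U_1$ by \eqref{eq:diag}. Therefore
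\[
\sum_{i\in U_1}q_i(B)^2\le C\kappa^2dk\le Cd^2k\left(p+\frac Ld\right).
\]
Adding the two contributions,
\begin{equation}\label{eq:second}
\sum_{i\in U}q_i(B)^2\le Cd^2k\left(u+p+\frac Ld\right).
\end{equation}
Use \eqref{eq:first} if $u\le p^2$, and \eqref{eq:second} otherwise. In both cases the sum is at most $Cd^2k(\sqrt u+L/d)$. Since $\sqrt u\le C(m/n)^{1/4}$, the lemma follows.
\end{proof}

\noindent{\bf Proof of Lemma \ref{lem:deloc} when $L\ge4\log n$.}
We work on the event of Lemma \ref{lem:triangle}. Let $\theta=\tb(G)$. By \eqref{eq:upper} and \eqref{eq:hoffman}, $c\sqrt d\le\theta-1\le C\sqrt d$.

Let $X$ be a maximizer, with diagonal $\pi$. By \eqref{eq:kkt}, \eqref{eq:replace} and the Cauchy--Schwarz inequality,
\[
(\theta-1)\pi_i=\sum_jX_{ij}\xi_{ij}\le\sqrt{\pi_i}\,\sqrt{\xi_i^TX\xi_i}.
\]
Thus
\begin{equation}\label{eq:key}
c\,d\,\pi_i\le\xi_i^TX\xi_i\qquad\text{for all }i .
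\end{equation}

Fix an integer $a_0\ge1$ and partition $[n]$ into the sets
\[
S_0=\{j:n\pi_j\le2^{a_0}\},
\qquad
S_a=\{j:2^a<n\pi_j\le2^{a+1}\},\quad a_0\le a\le\log_2n .
\]
Since $v\mapsto\sqrt{v^TXv}$ is a seminorm, we have $\sqrt{\xi_i^TX\xi_i}\le\sum_a\sqrt{\xi_i^TX_{S_a}\xi_i}$. Take square roots in \eqref{eq:key}, multiply by $\sqrt{\pi_i}$, and take Euclidean norms in $i$. This gives
\begin{equation}\label{eq:levels}
c\sqrt d\,\|\pi\|\le\sum_a\sqrt{T_a},
\qquad
T_a=\sum_i\pi_i\,\xi_i^TX_{S_a}\xi_i .
\end{equation}

The matrix $n2^{-a_0}X_{S_0}$ belongs to $\cB(S_0)$. By the Cauchy--Schwarz inequality and Lemma \ref{lem:triangle} with $m=n$,
\[
T_0\le C2^{a_0}d\,\|\pi\|/\sqrt n .
\]

For $a\ge a_0$, let $U_a=\{i:n\pi_i>2^{a/2}\}$. Then $S_a\subset U_a$ and $|U_a|\le n2^{-a/2}$. By the definition of $S_a$,
\[
\pi(S_a)\le n2^{-a}\|\pi\|^2
\qquad\text{and}\qquad
\frac{2^a}{n}\sqrt{|S_a|}\le\|\pi\| .
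\]
The vertices outside $U_a$ contribute to $T_a$ at most
\[
\frac{2^{a/2}}n\,\tr(\Xi X_{S_a}\Xi)\le\frac{2^{a/2}}n\,Cd\,\pi(S_a)\le Cd\,2^{-a/2}\|\pi\|^2 .
\]
For the vertices in $U_a$, apply Lemma \ref{lem:triangle} to $n2^{-a-1}X_{S_a}\in\cB(S_a)$ with $m=|U_a|$. They contribute at most
\[
\|\pi\|\cdot\frac{2^{a+1}}n\cdot Cd\sqrt{|S_a|}\left(2^{-a/16}+\sqrt{L/d}\right)
\le Cd\,\|\pi\|^2\left(2^{-a/16}+\sqrt{L/d}\right).
\]
There are at most $\log_2n$ values $a\ge a_0$, and $(L/d)^{1/4}=\varepsilon^{1/4}/\log n$. Hence \eqref{eq:levels} yields
\[
c\,\|\pi\|\le\left(\frac{C2^{a_0}\|\pi\|}{\sqrt n}\right)^{1/2}+C\left(2^{-a_0/32}+\varepsilon^{1/4}\right)\|\pi\| .
\]
Choose $a_0$ large and $\varepsilon$ small, so that the last term is at most half of the left-hand side. Then $\|\pi\|\le C/\sqrt n$. The exceptional probability is at most $3e^{-L}\le\delta$. \qed

\subsection{Delocalization bounds for small degrees}\label{sec:sparse}

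It remains to treat $L<4\log n$. In this case $d_0\le d\le\log^6n$, and it suffices to bound the exceptional probability by $Cn^{-4}$. The bounds \eqref{eq:norms} with $L$ much smaller than $d$ are no longer available, and $\|\Xi\|$ may far exceed $\sqrt d$ because of vertices of high degree. We therefore iterate \eqref{eq:kkt} over growing neighborhoods, in the spirit of the power iteration in \cite{Mi,LMZ}.

Let $H$ be the set of vertices of degree larger than $2d$. Let $A'$ be the adjacency matrix of the graph obtained by deleting all edges that meet $H$.

\begin{lemma}\label{lem:sparse}
If $d_0\le d\le\log^6n$, then with probability at least $1-Cn^{-4}$ the following hold.
\begin{enumerate}
\item[(a)] Every set $S$ with $|S|\le n/d^2$ spans at most $3|S|$ edges.
\item[(b)] For all nonempty $S$ and all $k\ge0$, we have $|N^k[S]|\le16(2d)^k|S|\log(en/|S|)$.
\item[(c)] $|N[H]|\le n/d^{10}$.
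\item[(d)] $\|A'-\E A\|\le C\sqrt d$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The probability of failure is at most
\[
\sum_{7\le s\le n/d^2}\binom ns\left(\frac{esp}6\right)^{3s}\le\sum_{7\le s\le n/d^2}\left(\frac{d^3s^2}{n^2}\right)^s\le n^{-4}.
\]
Here the base is at most $d^3/n$ for $s\le\sqrt n$, and at most $1/d$ for the remaining $s$.

(b) Fix $S$, and put $s=|S|$ and $\ell=\log(en/s)$. Let $Z_j$ be the number of vertices at distance exactly $j$ from $S$. Given the first $j$ levels, $Z_{j+1}$ is dominated by a binomial variable with parameters $nZ_j$ and $p$. So for $\alpha\in[0,1]$, the conditional expectation of $e^{\alpha Z_{j+1}}$ is at most $e^{2d\alpha Z_j}$. By induction, $\E\exp(Z_j/(2d)^j)\le e^s$, and hence
\[
\PR\{Z_j>8\ell s(2d)^j\}\le e^{-7\ell s}.
\]
There are at most $e^{\ell s}$ sets of size $s$, and $\ell s\ge\log n$. A union bound over $S$, $s$ and $j<n$ costs at most $n^{-4}$. Summing over $j\le k$ gives (b).

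(c) Suppose that (a) holds and $|H|\ge s:=\lceil n/d^{13}\rceil$. Then some set of size $s$ sends at least $(2d-6)s\ge3ds/2$ edges to its complement. By Chernoff's bound, this has probability at most
\[
(ed^{13})^se^{-ds/12}\le e^{-s}\le n^{-4}.
\]
Thus $|H|\le n/d^{13}$, and (b) with $k=1$ gives (c).

(d) We use a theorem of Le, Levina, and Vershynin \cite[Theorem 1.1]{LLV}. For $r\ge1$, the following holds with probability at least $1-n^{-r}$. If the weights of the edges meeting any set of at most $10n/d$ vertices are reduced arbitrarily, and the resulting graph has adjacency matrix $A'$ and maximum degree $d'$, then $\|A'-\E A\|\le Cr^{3/2}(\sqrt d+\sqrt{d'})$. Apply this with $r=4$ and the set $H$, so that $d'\le2d$.
\end{proof}

\noindent{\bf Proof of Lemma \ref{lem:deloc} when $L<4\log n$.}
We work on the event of Lemma \ref{lem:sparse}. Let $X$ be a maximizer, with diagonal $\pi$ and value $\theta$.

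By (a), a set $T$ with $|T|\le n/d^2$ induces a $6$-degenerate graph, so it is a union of seven independent sets. For an independent set $I$ we have $\one_I^TX\one_I=\pi(I)$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:seven}
\one_T^TX\one_T\le7\pi(T)\qquad\text{whenever }|T|\le n/d^2 .
\end{equation}
By (d) and \eqref{eq:hoffman}, $\theta\ge c\sqrt d$. For the upper bound, let $W=[n]\setminus H$ and note that $\|\Xi_W\|\le C\sqrt d$ by (d). Then \eqref{eq:upper} and \eqref{eq:seven} give
\[
\theta\le2\,\one_W^TX\one_W+2\,\one_H^TX\one_H\le C\sqrt d .
\]

Suppose that $|N[T]|\le n/d^2$. By \eqref{eq:kkt}, the Cauchy--Schwarz inequality and \eqref{eq:seven},
\[
\theta\,\pi(T)=\one_T^TX\one_{N[T]}\le7\sqrt{\pi(T)\,\pi(N[T])}.
\]
Therefore
\begin{equation}\label{eq:grow}
\pi(T)\le\frac Cd\,\pi(N[T])\qquad\text{whenever }|N[T]|\le n/d^2 .
\end{equation}

We first show that small sets carry little of $\|\pi\|^2$. Let $\pi_{(1)}\ge\pi_{(2)}\ge\cdots$ be the ordered coordinates of $\pi$. Fix $s\le n/d^{10}$, and let $S$ index the $s$ largest coordinates. Put
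\[
\ell=\log(en/s)\ge10\log d,
\qquad
k=\left\lfloor\frac{\ell}{4\log(2d)}\right\rfloor .
\]
By (b), $|N^k[S]|\le16e\,\ell e^{-3\ell/4}n\le n/d^2$. So we may apply \eqref{eq:grow} $k$ times, and then the Cauchy--Schwarz inequality and (b):
\[
s\,\pi_{(s)}\le\pi(S)\le\left(\frac Cd\right)^k\|\pi\|\sqrt{16(2d)^ks\ell}\le4\|\pi\|\sqrt{s\ell}\,(2d)^{-k/4}.
\]
The last step uses $d\ge d_0$. Since $(2d)^{-k/4}\le(2d)^{1/4}e^{-\ell/16}$, we obtain
\[
\pi_{(s)}^2\le C\sqrt d\,\|\pi\|^2\,\frac{\ell e^{-\ell/8}}{s}\le C\sqrt d\,\|\pi\|^2\,\frac{(s/n)^{1/10}}s .
\]
Summing over $s\le n/d^{10}$ gives at most $C\|\pi\|^2/\sqrt d\le\|\pi\|^2/2$. By (c), it follows that
\[
\sum_{i\notin N[H]}\pi_i^2\ge\frac12\|\pi\|^2 .
\]

For $i\notin N[H]$, the $i$-th rows of $A$ and $A'$ agree, and $|N(i)|\le2d$. So \eqref{eq:grow} with $T=\{i\}$ gives $\pi_i\le(C/d)((A'+I)\pi)_i$. Using (d) and $\pi^T(\E A)\pi\le p$,
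\[
\frac12\|\pi\|^2\le\frac Cd\,\pi^T(A'+I)\pi\le\frac Cd\left(p+\sqrt d\,\|\pi\|^2\right).
\]
For $d\ge d_0$ this implies $\|\pi\|^2\le C/n$. \qed

\subsection{Proof of Proposition \ref{prop:lower}}

The function $f(p)=\E\tb_p$ is a nondecreasing polynomial. By Lemma \ref{lem:deloc},
\begin{equation}\label{eq:mean}
c\sqrt{np}\le f(p)\le C\sqrt{np}\qquad\text{for }p\in[d_0/n,p_0].
\end{equation}
If $K$ is large enough, then $f(Kq)-f(q)\ge\sqrt{nq}$. Hence $f'(p)\ge\sqrt{n/q}/K$ for some $p\in[q,Kq]$. Let $Y$ be the number of edges of $G(n,p)$. Then $p(1-p)f'(p)=\mathrm{Cov}(\tb_p,Y)$, and the Cauchy--Schwarz inequality gives
\[
\var(\tb_p)\ge\frac{p(1-p)f'(p)^2}{\binom n2}\ge\frac cn .
\]
\qed

\subsection{Proof of Proposition \ref{prop:unif}}

By continuity of $f$ and \eqref{eq:mean}, there is a grid $d_0/n=q_1\le\dots\le q_J=p_0$ with $J\le n$ and
\[
f(q_{j+1})\le(1+n^{-1/2})f(q_j).
\]
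By \eqref{eq:mean} again, $q_{j+1}\le Cq_j$ and $f(q_{j+1})-f(q_j)\le C\sqrt{q_j}$.

By Theorem \ref{thm:var}, the mean and the median of $\tb_p$ differ by at most $C\sqrt p$. Theorem \ref{thm:tail} and a union bound then show that, with probability at least $1-Cn^{-3}$,
\[
|\tb_{q_j}-f(q_j)|\le C\sqrt{q_j\log n}\qquad\text{for all }j .
\]
Under the coupling, both $\tb_p$ and $f(p)$ are nondecreasing in $p$. So the bound extends to every $p\in[q_j,q_{j+1}]$. \qed

\end{document}
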